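\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\QVH}{\mathcal{QVH}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bs}{\backslash}
\newcommand{\pf}{{\it Proof.} }
\newcommand{\epf}{\hfill $\Box$\medskip}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[On profinite rigidity]{On profinite rigidity of hyperbolic $\QVH$-groups}
\author{Claude}
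\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a hyperbolic $\QVH$-group (equivalently, a cubulated hyperbolic group) whose boundary is connected and has no local cut points. We prove that if $H$ is any finitely generated residually finite group and $\Phi:\wh H\to\wh G$ is an isomorphism of profinite completions, then $\Phi(H)$ is conjugate into $G$. It follows that $G$ is determined by its finite quotients among all hyperbolic $\QVH$-groups, and that $\Out(G)\cong\Out(\wh G)$. If $G$ is also subgroup separable, then it is determined by its finite quotients among all finitely generated residually finite groups. The theorem applies to cubulated closed hyperbolic manifolds of every dimension at least $3$ and to random groups at density less than $1/6$.
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated residually finite group $G$ is {\it profinitely rigid} in a class of groups if every group in the class with the same finite quotients as $G$ is isomorphic to $G$. It is {\it absolutely} profinitely rigid if this holds in the class of all finitely generated residually finite groups.

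Separability properties say that finite quotients tell apart objects inside one group, and for hyperbolic $\QVH$-groups much is known about them. These groups have separable quasiconvex subgroups~\cite{HW} and are hereditarily conjugacy separable~\cite{MZ}. Bogopolski and Bux~\cite{BB} proved that, in the torsion-free case, non-conjugate quasiconvex subgroups stay non-conjugate in some finite quotient; see also~\cite{CZ}. Their proof shows that a subgroup which is elementwise conjugate into a quasiconvex subgroup is virtually conjugate into it.

Much less is known about whether finite quotients tell apart the groups themselves. Fuchsian groups were treated in~\cite{BCR}, and some arithmetic Kleinian groups were shown to be absolutely profinitely rigid in~\cite{BMRS}. Liu~\cite{Liu} proved that only finitely many lattices in ${\rm PSL}_2(\mathbb C)$ share a profinite completion. Recently Xu~\cite{Xu} proved that these lattices are profinitely rigid among themselves and satisfy $\Out(G)\cong\Out(\wh G)$; another proof was given by Hou~\cite{Hou}. These last results rest on the virtual fibering of $3$-manifolds. Here we prove a general theorem, which has the form of an into-conjugacy statement for dense subgroups of $\wh G$. We use the following terminology.

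\begin{enumerate}
\item[(1)] By theorems of Wise~\cite{Wise} and Agol~\cite{Agol}, a hyperbolic group lies in the class $\QVH$ if and only if it is virtually compact special, and if and only if it acts properly and cocompactly on a CAT(0) cube complex.

\smallskip
\item[(2)] A hyperbolic group is {\it rigid} if its boundary is nonempty, connected and without local cut points. By~\cite{Bow,Swarup}, this means that the group is one-ended, is not virtually a surface group, and does not split over a two-ended subgroup.

\smallskip
\item[(3)] A {\it Grothendieck subgroup} of $G$ is a finitely generated subgroup $H$ whose inclusion induces an isomorphism $\wh H\to\wh G$.
\end{enumerate}

\medskip

{\bf Theorem A.} (see Theorem~\ref{main})
{\it Let $G$ be a rigid hyperbolic $\QVH$-group, let $H$ be an arbitrary finitely generated residually finite group, and let $\Phi:\wh H\to\wh G$ be an isomorphism. Then $\Phi(H)$ is conjugate in $\wh G$ into $G$.}

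\medskip

This has three consequences.

\medskip

{\bf Corollary B.} (see Corollary~\ref{corB})
{\it Let $G$ and $H$ be hyperbolic $\QVH$-groups, with $G$ rigid. Up to an inner automorphism, every isomorphism $\wh H\to\wh G$ is induced by an isomorphism $H\to G$. In particular, $G$ is profinitely rigid among hyperbolic $\QVH$-groups. The natural map $\Out(G)\to\Out(\wh G)$ is an isomorphism.}

\medskip

{\bf Corollary C.} (see Corollary~\ref{corC})
{\it A rigid hyperbolic $\QVH$-group is absolutely profinitely rigid if and only if it has no proper Grothendieck subgroup. This is the case if the group is LERF, for instance if it is locally quasiconvex.}

\medskip

{\bf Corollary D.} (see Corollary~\ref{corD})
{\it Let $K_1,K_2$ be quasiconvex subgroups of a torsion-free rigid hyperbolic $\QVH$-group $G$. If an automorphism of $\wh G$ carries $\ov{K_1}$ to $\ov{K_2}$, then an automorphism of $G$ carries $K_1$ to $K_2$.}

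\medskip

{\bf Remark.} (1) The following are rigid hyperbolic $\QVH$-groups:
\begin{itemize}
\item fundamental groups of closed hyperbolic $3$-manifolds~\cite{BW,Agol}, and of closed arithmetic hyperbolic $n$-manifolds of simplest type for all $n\geqslant 3$~\cite{BHW};
\item with overwhelming probability, random groups at a positive density less than $1/6$~\cite{OW,DGP};
\item mapping tori of atoroidal fully irreducible automorphisms of free groups~\cite{HaW,KK}.
\end{itemize}

(2) Neither hypothesis on $G$ can be dropped. Theorem~A fails for free groups and surface groups, where $\Out(\wh G)$ is uncountable. Cocompact lattices in ${\rm PU}(n,1)$, $n\geqslant 2$, are rigid hyperbolic groups, and Stover~\cite{Stover} found non-isomorphic ones with isomorphic completions. We make no claim about groups that split over virtually cyclic subgroups.

\medskip

Section~2 collects known facts, and Section~3 derives the corollaries from Theorem~A. The remaining sections prove the theorem. In Section~4 we cut $G$ along widely spaced hyperplanes and show that the vertex groups are one-ended. Section~5 turns this into a statement about finite covers. In Section~6 we deduce that the edges of the splitting can be read off from the twisted cohomology of $\wh G$. In Section~7 this is used to show that the free group of the underlying graph is matched by a free quotient of $H$. In Section~8 we pass to a limit of such quotients, and the Rips theory shows that $H$ acts on ordinary trees inside certain profinite trees of $G$. In Section~9 we show that $H$ is elementwise conjugate into $G$, and then that it is conjugate into $G$.

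\section{Quasiconvex subgroups and profinite trees}

In this section $G$ is a hyperbolic $\QVH$-group and $\Pi=\wh G$. A bar denotes closure in $\Pi$.

\begin{thm}\label{known}
Let $K,L$ be quasiconvex subgroups of $G$.
\begin{enumerate}
\item[{\rm (1)}] The sets $K$ and $KL$ are separable, and $\ov K=\wh K$ {\rm \cite{HW,M1}}.
\item[{\rm (2)}] $\ov K\cap\ov L=\ov{K\cap L}$ {\rm \cite{WZ,M3}}.
\item[{\rm (3)}] The closures of a finite malnormal family of quasiconvex subgroups form a malnormal family in $\Pi$ {\rm \cite[Theorem 3.3]{WZ}}.
\item[{\rm (4)}] $G$ is hereditarily conjugacy separable {\rm \cite{MZ}}. Hence $C_\Pi(g)=\ov{C_G(g)}$ for all $g\in G$ {\rm \cite{M2}}.
\end{enumerate}
\end{thm}

\begin{lem}\label{small}
Suppose that $\ov K$ meets every $\Pi$-conjugate of $\ov L$ trivially, and let $G_0$ have finite index in $G$. Then every sufficiently small finite index subgroup $G'\geqslant K$ satisfies $G'\cap L^g\leqslant G_0$ for all $g\in G$.
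\end{lem}

\pf The union of the conjugates of $\ov L$, with $\ov{G_0}$ removed, is compact and misses $\ov K$. So it misses some open subgroup containing $\ov K$.\epf

\begin{lem}\label{normal}
If $H\leqslant G$ is non-elementary, $y\in\Pi$ and $yHy^{-1}\leqslant G$, then $y\in G$.
\end{lem}

\pf Choose $a,b\in H$ whose centralizers $A,B$ in $G$ have finite intersection. By Theorem~\ref{known}(4), $y\in g_1\ov A\cap g_2\ov B$ for some $g_1,g_2\in G$. Since $AB$ is separable, $g_1^{-1}g_2\in AB$, so we may take $g_1=g_2$. Then $g_1^{-1}y\in\ov A\cap\ov B=A\cap B$.\epf

We use the following properties of profinite trees; see~\cite[Chapters 2, 4 and 6]{Ribes}. All our actions are without inversions.

\begin{enumerate}
\item[(T1)] The sequence $0\to\Fp[[E]]\to\Fp[[V]]\to\Fp\to0$ is exact, where $E$ and $V$ are the spaces of edges and vertices. Closed connected subgraphs are profinite trees.
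\item[(T2)] The fixed set of a group is empty or a subtree. Finite groups fix vertices.
\item[(T3)] A profinite group has a minimal invariant subtree, which is unique if it has more than one vertex. So a group that fixes a vertex fixes one in every invariant subtree.
\item[(T4)] The quotient by a closed subgroup that is topologically generated by elements fixing vertices is a profinite tree.
\end{enumerate}

A {\it component} of a profinite tree will always mean a connected component of the underlying abstract graph. It is an ordinary tree. Segments and distances are taken in components.

A {\it quasiconvex $G$-tree} is a cocompact simplicial $G$-tree $T$ with quasiconvex edge stabilizers. Its vertex stabilizers are quasiconvex too~\cite[Proposition 1.2]{Bow}. Replacing each orbit $G/G_x$ by $\Pi/\ov{G_x}$ gives the standard profinite tree $\wh T$, in which $T$ is dense.

\begin{lem}\label{elliptic}
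Let $T_1,\dots,T_n$ be quasiconvex $G$-trees. If a nontrivial element $h\in\Pi$ fixes a vertex in each $\wh T_j$, then a nontrivial element of $G$ fixes a vertex in each $T_j$.
\end{lem}

\pf Suppose that a conjugate of $h$ lies in $\ov B$, where $B$ is quasiconvex and elliptic in $T_1,\dots,T_{j-1}$. Choose a $B$-cocompact subtree $T'$ of $T_j$. By (T3), this conjugate fixes a vertex of the closure $\ov B\,T'$ of $T'$. So a further conjugate lies in $\ov B\cap\ov{G_x}=\ov{B\cap G_x}$ for some vertex $x$ of $T'$. Starting from $B=G$, we arrive at a nontrivial subgroup of $G$ that is elliptic in all the trees.\epf

\section{Corollaries}

Here we assume Theorem~\ref{main} and Proposition~\ref{nosplit}, whose proofs do not use this section. Let $G$ be a rigid hyperbolic $\QVH$-group.

\begin{cor}\label{corB}
If $H$ is a hyperbolic $\QVH$-group and $\Phi:\wh H\to\wh G$ is an isomorphism, then $\Phi(H)$ is conjugate to $G$. The map $\Out(G)\to\Out(\wh G)$ is bijective.
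\end{cor}

\pf By Proposition~\ref{nosplit}, some torsion-free finite index subgroup of $H$ has no splitting over an abelian subgroup. Hence $H$ is rigid, and Theorem~\ref{main} applies in both directions. Identify the completions so that $H\leqslant G$. Then $yGy^{-1}\leqslant H$ for some $y\in\wh G$. Lemma~\ref{normal} gives $y\in G$, so $H=G$. This also shows that $\Out(G)\to\Out(\wh G)$ is onto. It is injective by Lemma~\ref{normal}.\epf

\begin{cor}\label{corC}
$G$ is absolutely profinitely rigid if and only if it has no proper Grothendieck subgroup. This holds if $G$ is LERF.
\end{cor}

\pf By Theorem~\ref{main}, every finitely generated residually finite group with completion $\wh G$ is isomorphic to a Grothendieck subgroup. By the preceding proof, a Grothendieck subgroup isomorphic to $G$ equals $G$. A LERF group has no proper finitely generated dense subgroup.\epf

\begin{cor}\label{corD}
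Let $G$ be torsion-free. Two quasiconvex subgroups whose closures are equivalent under ${\rm Aut}(\wh G)$ are equivalent under ${\rm Aut}(G)$.
\end{cor}

\pf By Corollary~\ref{corB}, after applying an automorphism of $G$ the closures are conjugate. Then the subgroups are conjugate by~\cite[Corollary C]{BB}.\epf

\section{Splittings with one-ended vertex groups}

Let a hyperbolic group $G$ act freely and cocompactly on a CAT(0) cube complex $\tX$, and put $X=G\bs\tX$. We use the path metric of the $1$-skeleton. Halfspaces and convex sets are full subcomplexes. The gate projection onto a convex set $Z$ is denoted by $\pi_Z$. It is $1$-Lipschitz, and preimages of convex sets under $\pi_Z$ are convex.

By hyperbolicity there is $\kappa$ such that $\diam\pi_Z(Z')\leqslant\kappa$ for all convex sets with $d(Z,Z')\geqslant\kappa$. The convex hull of a quasiconvex set lies in a neighborhood of it, whose size depends only on the quasiconvexity constant~\cite[Theorem 2.28]{Hag1}. Let $\Delta$ be such a size for all sets in which any two points are joined by a concatenation of at most four geodesics.

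Let $Z^{+1}$ be the union of the cubes that meet $Z$, and let $Z^{+r}$ be the $r$-th iterate. It is convex if $Z$ is. The {\it thickening} of a hyperplane with carrier $N$ is $Y=N^{+\kappa}$.

\begin{lem}\label{thick}
There is a constant $D$ such that every thickening $Y$ has the following properties.
\begin{enumerate}
\item[{\rm (1)}] If $Z$ is convex and disjoint from $Y$, then $\diam\pi_Y(Z)\leqslant D$.
\item[{\rm (2)}] For any set $Z$, every edge of $\hull(Z\cup Y)$ that leaves $Y$ starts within distance $D$ of $\pi_Y(Z)$.
\end{enumerate}
Moreover, the hull of a finite set and finitely many disjoint thickenings has only finitely many vertices outside these thickenings.
\end{lem}

\pf In (1), $\pi_N(Z)=\pi_N(\pi_Y(Z))$ has diameter at most $\kappa$, and $\pi_N$ moves points of $Y$ a bounded distance. In (2), the edge enters a halfspace that meets $Z$ and misses $Y$; apply (1) to this halfspace. In the last statement, the hull lies in a bounded neighborhood of the union. By (1) and (2), the vertices of the hull outside a given thickening project to a bounded subset of it.\epf

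A $G$-invariant family $\cW$ of hyperplanes is {\it sparse} if $G$ inverts none of them and no cube meets the thickenings of two of them. Removing the open carriers of $\cW$ leaves convex {\it vertex spaces} $\tX_v$, indexed by the vertices of a quasiconvex $G$-tree. By Lemma~\ref{thick}(1), the stabilizers of distinct edges of this tree meet trivially.

Halfspace stabilizers are separable. So after passing to a finite index subgroup, we can make each orbit of hyperplanes sparse, with its members as far apart as we wish.

\begin{thm}[{Shepherd~\cite[Theorem 1.5]{Shep}}]\label{shep}
Every one-ended cubulated group has a cubulation in which all halfspaces are one-ended and all quarterspaces are deep.
\end{thm}

A quarterspace is the intersection of two transverse halfspaces, and deep quarterspaces are unbounded. The complex constructed in~\cite{Shep} is also essential, that is, every halfspace contains arbitrarily large balls. (The first of the two modifications made there produces an essential complex, and the second preserves this by~\cite[Theorem 1.4(4)]{Shep}.) We call such a cubulation {\it good}. Its hyperplanes are unbounded, since $\tX$ is one-ended. Hence every nonempty intersection of two halfspaces is connected and unbounded.

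In the rest of this section the cubulation is good. We fix a prime $p$ and take coefficients in $\Fp$. Chains may have infinite support, while cochains have finite support unless we say otherwise. For a nonempty convex set $Z$, let $O(Z)$ be the union of the cubes disjoint from $Z$. It is the union of the halfspaces disjoint from $Z$, and each vertex lies in finitely many of these.

\begin{lem}\label{exact}
{\rm (1)} Suppose that $K\leqslant G$ preserves $Z$ and acts freely on the set of halfspaces disjoint from $Z$. Then every $K$-invariant $1$-cycle in $O(Z)$ bounds a $K$-invariant $2$-chain in $O(Z)$.

{\rm (2)} If $c$ is a $1$-cochain with $\delta c=0$ on $O(Z)$, then $c-\delta\varphi$ vanishes on $O(Z)$ for some $0$-cochain $\varphi$.
\end{lem}

\pf Write the cycle as $\sum\gamma_\h$, where $\h$ runs over the halfspaces disjoint from $Z$ and $\gamma_\h$ is a chain in $\h$. Since $\sum\partial\gamma_\h=0$, we can write $\partial\gamma_\h=\sum_{\h'\ne\h}\mu_{\h\h'}$ with $0$-chains $\mu_{\h\h'}=-\mu_{\h'\h}$ in $\h\cap\h'$. A nonempty intersection is connected and unbounded, so $\mu_{\h\h'}=\partial\nu_{\h\h'}$ for chains $\nu_{\h\h'}=-\nu_{\h'\h}$ in it. The cycles $\gamma_\h-\sum_{\h'}\nu_{\h\h'}$ add up to the given one. Each of them bounds in $\h$, because $\h$ is one-ended and simply connected. All choices can be made equivariantly, since the torsion-free group $K$ acts freely on cells, on these halfspaces, and on unordered pairs of them. This proves (1). Statement (2) is dual to the case $K=1$.\epf

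Let $M$ be the space of $2$-cochains on $\tX$ modulo coboundaries. Let $M_Z\subseteq M$ be spanned by the squares that meet $Z$.

\begin{lem}\label{indep}
If $G$ is rigid, then there is $R$ such that $M_{Z_1}\cap M_{Z_2}=0$ for all convex sets with $d(Z_1,Z_2)\geqslant R$.
\end{lem}

\pf First we show that an element $g\ne1$ fixes no nonzero class in $M$. Suppose that $g\mu-\mu=\delta b$. Then $\sum_{n\in\mathbb Z}g^nb$ is a cocycle supported near the axis of $g$, so it equals $\delta\varphi$ for a function $\varphi$ of arbitrary support. This function is constant near each point of $\partial G\smallsetminus\{g^{\pm\infty}\}$. That set is connected, so we may assume that all these constants are $0$. Then the constant function $g\varphi-\varphi$ is zero.

The support of $\varphi$ lies near the axis. Otherwise we could translate far points of the support by powers of $g$, so that they accumulate at a boundary point other than $g^{\pm\infty}$. Hence $\varphi=\sum g^n\varphi_0$ with $\varphi_0$ finitely supported. Now $\sum g^n(b-\delta\varphi_0)=0$, so $b-\delta\varphi_0=gb'-b'$ for a finitely supported $b'$. The cochain $\mu-\delta b'$ is $g$-invariant and finitely supported, and so it is zero.

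Now suppose that $\mu_1-\mu_2=\delta c$, where $\mu_i$ is supported on squares that meet $Z_i$. By Lemma~\ref{exact}(2), we may assume that $c$ is supported on edges that meet $\hull(Z_1\cup Z_2)$. Let $x_0,\dots,x_d$ be a shortest path from $Z_1$ to $Z_2$. The hull lies within distance $\Delta$ of the union of this path with $Z_1$ and $Z_2$. Let $c_t$ be the restriction of $c$ to the edges within distance $t$ of $Z_1$. For $\Delta+10<t<d-\Delta-10$, the cochain $\mu_1-\delta c_t$ is supported in a ball of uniformly bounded radius about $x_t$. Up to the action of $G$, there are finitely many possibilities for the pair $(x_t,\mu_1-\delta c_t)$. So if $d$ is large, a nontrivial element of $G$ fixes the class of $\mu_1$, and this class is zero.\epf

The next proposition is the only place where we need rigidity. One-ended subgroups of infinite index in cubulated hyperbolic groups were constructed earlier by Wilton~\cite{Wilton}.

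\begin{prop}\label{oneend}
Let $G$ be rigid, and let $\cW$ be a sparse family whose carriers are pairwise at distance at least $R'=2(R+\Delta)$. Then the vertex groups of $\cW$ are one-ended.
\end{prop}

\pf We claim that the spaces $M_N$, for $N$ a carrier of $\cW$, are linearly independent. Given $N_1,\dots,N_m$, fix a vertex $o$, and let $N_1$ be farthest from $o$. A point $z$ on a shortest path from $o$ to $N_j$, $j\ne1$, satisfies $d(z,N_1)\geqslant d(z,N_j)$, and hence $d(z,N_1)\geqslant R'/2$. So the hull of $N_2,\dots,N_m$ and these paths is at distance at least $R$ from $N_1$. The claim follows from Lemma~\ref{indep} by induction.

Let $c$ be a finitely supported $1$-cocycle on $\tX_v$, extended by zero. Then $\delta c=\sum\mu_i$, where $\mu_i$ is supported on squares crossed by the $i$-th hyperplane of $\cW$ adjacent to $\tX_v$. By the claim, $\mu_i=\delta b_i$. By Lemma~\ref{exact}(2), we may assume that $b_i$ vanishes on the side of this hyperplane that contains $\tX_v$. Then $c-\sum b_i$ is a cocycle on $\tX$ that agrees with $c$ on $\tX_v$. It is the coboundary of a finitely supported function, because $\tX$ is one-ended. So the unbounded complex $\tX_v$ has $H^1_c=0$, and is one-ended.\epf

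\section{Passing to finite covers}

Lemma~\ref{exact} produces infinite chains. Finite quotients only see periodic chains, so we need to make them periodic. The cubulation in this section is arbitrary until Proposition~\ref{transfer}.

\begin{defn}{\rm
A {\it system} $\cS$ assigns, $G$-equivariantly, a finite $\Fp$-vector space $\cS_x$ to each vertex of $\tX$ and a subspace of $\cS_x\times\cS_y$ to each edge $[x,y]$. A {\it solution} on a subcomplex is a choice of $s_x\in\cS_x$ for its vertices that satisfies the conditions for its edges. The system is {\it flabby} if every solution on a convex set extends to $\tX$. A solution is {\it periodic} if it is invariant under a finite index subgroup of the acting group.}
\end{defn}

\begin{thm}\label{closing}
Suppose that the hyperplanes of $\tX$ are partitioned into sparse families, and let $\cS$ be a flabby system.
\begin{enumerate}
\item[{\rm (1)}] Every element of $\cS_x$ is the value at $x$ of a periodic solution on $\tX$.
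\item[{\rm (2)}] Let $W$ be the stabilizer and $Y$ the thickening of a hyperplane. Every $W$-invariant solution on $\tX$ agrees on $Y$ with a $W$-invariant periodic solution.
\end{enumerate}
\end{thm}

The restriction of a flabby system to a vertex space is flabby, so we can use induction along a hierarchy. To glue solutions on vertex spaces, we first allow only finitely many patterns along each hyperplane.

We will use the following recoding. Suppose that we have convex sets $B_x\ni x$, depending equivariantly on the vertex $x$. Assume that $y\in B_x$ if and only if $x\in B_y$, and that $B_Z=\bigcup_{x\in Z}B_x$ spans a convex set whenever $Z$ is convex. For $y\in B_Z$, the set of $x\in Z$ with $y\in B_x$ is $Z\cap B_y$. It is connected and contains $\pi_Z(y)$. Therefore a solution on $B_Z$ is the same as a family of solutions on the sets $B_x$, $x\in Z$, which fit together to a solution on $B_{[x,y]}$ for every edge $[x,y]$ of $Z$. Taking $B_x=\{x\}^{+r}$, we get a flabby system $\cS^{+r}$ whose solutions on $Z$ are the solutions of $\cS$ on $Z^{+r}$.

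Fix a sparse family $\cW$. In the next three lemmas, ``thickening'' means the thickening of a member of $\cW$.

\begin{lem}\label{Bx}
There are sets $B_x$ as above and a constant $\rho$ with the following property. If $x$ lies in a thickening, then $B_x$ contains it. All other vertices of $B_x$ are within distance $\rho$ of $x$.
\end{lem}

\pf Call two halfspaces {\it linked} if they meet or if some thickening meets both. Put $y\in B_x$ if every halfspace containing $x$ is linked to every halfspace containing $y$. This relation is symmetric, and it holds when $x$ and $y$ lie in one thickening.

Let $C(\h)$ be the hull of $\h$ and of all thickenings that meet $\h$. Then $B_x=\bigcap_{\h\ni x}C(\h)$, which is convex. If $Z$ is convex and meets $C(\h)$ for every $\h\ni y$, then all these sets contain $\pi_Z(y)$, so $y\in B_Z$. Thus the complement of $B_Z$ is the union of the halfspaces $\h$ with $C(\h)\cap Z=\varnothing$, and $B_Z$ is convex.

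Let $Z_x$ be the hull of the $\Delta$-ball about $x$ and of the thickenings that meet this ball. If $\h$ misses $Z_x$, then $x\notin C(\h)$. Hence $B_x\subseteq Z_x$. By Lemma~\ref{thick}, $B_x$ is finite outside finitely many thickenings. If a thickening $Y$ does not contain $x$, choose $\h\ni x$ disjoint from $Y$. By Lemma~\ref{thick}(1), the projection of $C(\h)$ to $Y$ is bounded, so $B_x\cap Y$ is finite. Cocompactness gives a uniform $\rho$.\epf

A {\it choice of types} assigns, equivariantly, a finite vector space of solutions on $Y$ to each thickening $Y$. Its elements are called {\it types}. It is {\it $D_1$-rich} if every solution on a convex subset of $Y$ of diameter at most $D_1$ extends to a type. Given types, let $\cS'$ be the recoding of $\cS$ by the sets of Lemma~\ref{Bx}, where we require in addition that the restriction to a thickening containing $x$ be a type. The spaces $\cS'_x$ are finite, so $\cS'$ is a system.

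\begin{lem}\label{types}
There is $D_1$ such that the following holds for every $D_1$-rich choice of types. The system $\cS'$ is flabby. Moreover, every type and every element of every $\cS_x$ occurs in a solution of $\cS'$ on $\tX$.
\end{lem}

\pf We have to extend a solution from a convex set $Z_0$ to $\tX$, so that it restricts to a type on every thickening. For flabbiness, $Z_0=B_Z$ with $Z$ convex, and the thickenings that meet $Z$ already carry types. In the other two cases $Z=\{x\}$, and $Z_0$ is either a thickening that contains $x$ and carries a type, or $\{x\}$. In all cases, each remaining thickening $Y$ satisfies $\diam\pi_Y(Z)\leqslant D$.

Let $Y'\ne Y$ be a thickening with $d(Y',Z)\leqslant d(Y,Z)$, and let $z\in Z$ and $y'\in Y'$ be closest points. We claim that $d(\pi_Y(z),\pi_Y(y'))\leqslant D$. Otherwise, by Lemma~\ref{thick}(1), no hyperplane separates both points from $Y$, and this gives $d(z,y')>d(z,Y)$, a contradiction. So $\pi_Y(Y')$ lies within distance $2D$ of $\pi_Y(Z)$.

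Well-order the remaining thickenings compatibly with their distance from $Z$. Suppose that the solution has been extended to the hull $Z'$ of $Z_0$ and of all predecessors of $Y$. By the previous paragraph and Lemma~\ref{Bx}, $\pi_Y(Z')$ has uniformly bounded diameter. By Lemma~\ref{thick}(2), there is a convex set $P\subseteq Y$ of uniformly bounded diameter $D_1$ that contains $Z'\cap Y$ and the starting points of all edges of $\hull(Z'\cup Y)$ leaving $Y$. Extend the solution to this hull by flabbiness of $\cS$. Then replace it on $Y$ by a type that agrees with it on $P$. The result is a solution, and it is unchanged on $Z'$. We take unions at limit stages and use flabbiness once more at the end.\epf

The next lemma solves gluing equations in the manner of~\cite{Agol}. Linearity makes this easy.

\begin{lem}\label{glue}
Suppose that Theorem~{\rm \ref{closing}(1)} holds for the vertex spaces of $\cW$, and fix a $D_1$-rich choice of types. Let $K\leqslant G_v$ be a quasiconvex subgroup whose closure meets all conjugates of the closures of the edge groups trivially. Let $s$ be a $K$-invariant periodic solution of $\cS'$ on $\tX_v$. Then some $K$-invariant periodic solution of $\cS$ on $\tX$ agrees with $s$ on $\tX_v$.
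\end{lem}

\pf By Lemma~\ref{types} and the hypothesis, we can choose, equivariantly, a finite vector space $P_u$ of periodic solutions of $\cS'$ on each $\tX_u$ that maps onto the space of types at every edge incident to $u$. We include $s$ in $P_v$. By Theorem~\ref{known}(1), there is a finite index normal subgroup $G_0$ such that $G_0\cap G_u$ acts trivially on $P_u$ for all $u$. By Lemma~\ref{small}, there is a finite index normal subgroup $G_2$ of $G$, contained in $G_0$, with $KG_2\cap G_e\leqslant G_0$ for all edges $e$. Put $G_1=KG_2\cap G_0$.

Let $m$ be a common multiple of the numbers $|P_u|$. For each vertex space of $G_1\bs\tX$ and each element of the corresponding $P_u$, take $m/|P_u|$ copies of the vertex space carrying this solution. Along any hyperplane of $G_1\bs\tX$ from $\cW$, there are $m$ copies on each side, and all types occur equally often on each side. So we can join the copies by carriers, matching equal types. We obtain a finite cover of $X$ with a solution of $\cS$.

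One of the copies is $(G_1\cap G_v)\bs\tX_v$ carrying $s$. It covers $(KG_2\cap G_v)\bs\tX_v$, say with degree $d$, and $s$ descends to the latter. This covering has degree one on each attaching region, because $KG_2\cap G_e=G_1\cap G_e$. So we can replace our copy by $d$ copies of $(KG_2\cap G_v)\bs\tX_v$. A component of the new cover containing one of them gives the required solution.\epf

{\it Proof of Theorem~\ref{closing}.} (1) We use induction on the number of families. If there are none, $\tX$ is a point. Otherwise let $\cW$ be one of them. The hyperplanes of each of its vertex spaces are partitioned into fewer sparse families. Apply the induction hypothesis to $\cS^{+r}$ on a vertex space adjacent to a thickening $Y$, with $r$ large. It shows that every solution on a convex subset of $Y$ of diameter at most $D_1$ extends to a periodic solution on $Y$. Up to the action of $G$ there are finitely many such solutions, so a $D_1$-rich choice of types exists. By Lemma~\ref{types}, the given element of $\cS_x$ comes from $\cS'_x$. By induction it occurs in a periodic solution of $\cS'$ on the vertex space containing $x$. Now apply Lemma~\ref{glue} with $K=1$.

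(2) Call a hyperplane {\it adjacent} to $Y$ if it is dual to an edge leaving $Y$. There are finitely many $W$-orbits of hyperplanes that cross $Y$ or are adjacent to it. By separability of double cosets, we can pass to a finite index subgroup containing $W$ in which no translate of an adjacent hyperplane crosses $Y$. The adjacent hyperplanes then lie in finitely many sparse families, no member of which crosses $Y$. By Lemma~\ref{thick}(1), no member is preserved by a nontrivial element of $W$.

We use induction on the number of these families. If there are none, then $\tX=Y$ and $G=W$. Otherwise let $\cW$ be one of them, and let $\tX_v\supseteq Y$. By induction, applied to $\cS^{+r}$ on $\tX_v$ for large $r$, there is a $W$-invariant $G_v$-periodic solution $s$ on $B_{\tX_v}$ that agrees with the given one on $Y$. Choose $D_1$-rich types as in (1), and enlarge them so that they contain the restrictions of $s$. This adds finitely many orbits of periodic solutions, and $s$ becomes a solution of $\cS'$ on $\tX_v$. The group $W$ and the edge groups of $\cW$ form a malnormal family. So Lemma~\ref{glue} applies with $K=W$, by Theorem~\ref{known}(3).\epf

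\begin{prop}\label{transfer}
{\rm (1)} Let $A$ be a torsion-free one-ended hyperbolic $\QVH$-group. Then the transfer $H_1(A;\Fp)\to H_1(A_0;\Fp)$ is zero for some finite index subgroup $A_0$.

{\rm (2)} Suppose that the cubulation of $G$ is good and that every orbit of hyperplanes is sparse. Let $W$ be the stabilizer and $Y$ the thickening of a hyperplane. Let $\gamma$ be an $\Fp$-cycle of dimension one in $X$ that misses the image of $Y$. Then the preimage of $\gamma$ bounds in $G'\bs\tX$ for some finite index subgroup $G'\geqslant W$.
\end{prop}

\pf For (1), we apply Theorem~\ref{shep} to $A$ and pass to a finite index subgroup, so that the cubulation is as in (2). Let $\gamma$ be any $1$-cycle in $X$, and let $\widetilde\gamma$ be its preimage in $\tX$. Let $\cS_x$ consist of the pairs $(\lambda,\sigma)$, where $\lambda\in\Fp$ and $\sigma$ is a chain on the squares containing $x$ such that $\partial\sigma=\lambda\widetilde\gamma$ on the edges containing $x$. Along an edge we require agreement of $\lambda$, and of $\sigma$ on the common squares.

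A solution on a convex set $Z$ is a pair $(\lambda,\sigma)$, with $\sigma$ a chain on the squares that meet $Z$, such that the cycle $\lambda\widetilde\gamma-\partial\sigma$ lies in $O(Z)$. By Lemma~\ref{exact}(1), the system is flabby. It has a solution with $\lambda=1$, since $\tX$ is one-ended. So it has a periodic one, and this proves (1). In (2), Lemmas~\ref{thick}(1) and~\ref{exact}(1) give a $W$-invariant solution with $\lambda=1$, and we apply Theorem~\ref{closing}(2).\epf

Part (1) is a profinite form of one-endedness. For related results on graphs of virtually free groups with virtually cyclic edge groups, see~\cite{JSZ}.

\section{When cohomology sees the edges of a splitting}

In Sections~6 and~7 we assume that the cubulation of $G$ is good, that every orbit of hyperplanes is sparse, and that $\cW$ is a nonempty sparse family with one-ended vertex groups. These conditions pass to finite index subgroups.

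Let $T$ be the tree of $\cW$, let $\Gamma=G\bs T$, and let $N$ be the normal subgroup generated by the vertex groups. Then $F=G/N=\pi_1\Gamma$ is free. A {\it graph module} is a finite dimensional representation of $G$, over a field of characteristic $p$, that factors through $F$.

For a vertex $v$ and an edge $e$ of $\Gamma$, let $X_v$ and $Y_e$ be the images in $X$ of the corresponding vertex space and thickening. Let $W_e$ be the stabilizer of a chosen lift of $e$. For a set $E$ of edges, let $X_E$ be the union of the cubes that miss all $Y_e$ with $e\in E$. For a module $V$ put
$$U_E(V)=\ker\bigl(H^1(X;V)\to H^1(X_E;V)\bigr),\qquad D_e(V)=H^1(X,X_{\{e\}};V).$$
We abbreviate $U_{\{e\}}$ to $U_e$. Since $\cW$ is sparse, $U_E=\sum_{e\in E}U_e$, and there is an exact sequence
$$0\to H^0(X;V)\to H^0(X_E;V)\to\bigoplus_{e\in E}D_e(V)\to U_E(V)\to0.\eqno{(6.1)}$$

The point of the next proposition is that one subgroup works for all graph modules.

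\begin{prop}\label{cores}
Suppose that $\Gamma$ has no loops, and let $e$ be an edge. For every sufficiently small finite index subgroup $G'\geqslant W_e$ and every graph module $V$, the image of the corestriction $H^1(G';V)\to H^1(G;V)$ is $U_e(V)$.
\end{prop}

\pf The union of the open cubes whose closures meet $Y_e$ lifts homeomorphically to $G'\bs\tX$. So the image contains $U_e(V)$. For the converse it suffices, by duality, to find $G'$, independent of $V$, such that every $1$-cycle $z$ in $X_{\{e\}}$ with coefficients in $V^*$ has null-homologous transfer. We construct $G'$ in three steps, writing $X_i=G_i\bs\tX$.

{\it Step 1.} The edge groups are infinite, so they have finite quotients of order divisible by $p$. By Theorem~\ref{known} and Lemma~\ref{small}, there is $G_1\geqslant W_e$ such that every elevation to $X_1$ of a hyperplane $e'\ne e$ of $\Gamma$ has degree divisible by $p$. The coefficients are constant on carriers, so the transfer of $z$ has total flux zero through each such elevation. After a homology inside these carriers, it does not cross them. It is then a sum of cycles $\gamma\otimes\xi$, where $\xi\in V^*$ and $\gamma$ is an $\Fp$-cycle in a vertex space of $X_1$ that misses the preimage of $Y_e$. There are finitely many such $\gamma$.

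{\it Step 2.} By Proposition~\ref{transfer}(2), there is $G_2$ with $W_e\leqslant G_2\leqslant G_1$ such that the preimage of each $\gamma$ bounds a chain $\sigma$ in $X_2$. Passing to a cover induced by a cover of the graph $G_2\bs T$, we may assume that this graph has no multiple edges. Let $\Sigma\subseteq X_2$ be the union of the carrier of the chosen lift of $e$ and the two adjacent vertex spaces. Since $e$ is not a loop, at most one of these two spaces carries a part $\gamma'$ of the preimage of $\gamma$.

The part of $\sigma$ in $\Sigma$ is a homology from $\gamma'$ to a sum of cycles in the sides of the other carriers attached to $\Sigma$. Push these cycles across their carriers. The coefficients $V^*$ are constant on the union of $\Sigma$ and these carriers. Thus the transfer of $z$ to $X_2$ is homologous to a sum of cycles in vertex spaces outside $\Sigma$.

{\it Step 3.} Let $A$ be the group of such a vertex space. By Theorem~\ref{known}(3) and (T2), a nontrivial element of $\ov{W_e}$ fixes only one edge of $\wh T$ and its endpoints. So $\ov{W_e}$ meets all $\ov{G_2}$-conjugates of $\ov A$ trivially. By Lemma~\ref{small}, a small $G'\geqslant W_e$ meets each $G_2$-conjugate of $A$ inside a subgroup given by Proposition~\ref{transfer}(1). The coefficients are constant on vertex spaces, so the transfer to $G'$ kills the remaining cycles.\epf

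Call the components of $X_{E(\Gamma)}$ {\it pieces}, where $E(\Gamma)$ is the set of all edges. Say that $G$ is {\it fine} if $\Gamma$ has no loops or multiple edges and every piece is adjacent to at least three of the sets $Y_e$. Call a connected subcomplex of $X$ {\it trivial} if its fundamental group has trivial image in $F$. Let $E(v)$ be the set of edges at $v$.

\begin{lem}\label{fine}
{\rm (1)} Every finite index subgroup of $G$ contains a fine finite index subgroup that is normal in $G$.

{\rm (2)} If $G$ is fine, then no component of any $X_{\{e\}}$ is trivial, and the only trivial components of $X_{E(v)}$ are the pieces in $X_v$.
\end{lem}

\pf (1) Let $C$ be a component of the complement of all thickenings of $\cW$ in $\tX$. Suppose that it is adjacent to no thickenings other than $Y_1,Y_2$. Choose halfspaces $\h_i$ that contain a given vertex of $C$ and miss $Y_i$. Then $\h_1\cap\h_2\subseteq C$, so $C$ is infinite. By Lemma~\ref{thick}, $C$ has a vertex outside $\hull(Y_1\cup Y_2)$, and hence contains a halfspace. This is impossible, because halfspaces contain arbitrarily large balls.

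So each $C$ is adjacent to three thickenings. There are finitely many orbits of components. By separability, the three thickenings lie in different orbits of every sufficiently small finite index normal subgroup. A characteristic cover of the quotient graph then removes loops and multiple edges.

(2) Start from a piece in the given component. Each piece that we reach is adjacent to at most one of the removed sets $Y_e$. So we can leave it through a set $Y_{e'}$ that has not been removed and through which we did not enter, and cross to a piece on the other side. The resulting path in $\Gamma$ never backtracks. Eventually we enter some piece through the same edge twice, and this gives a loop with nontrivial image in $F$.\epf

The {\it configuration} of $V$ is the vector space $H^1(X;V)$ with the subspaces $U_e(V)$, indexed by the edges of $\Gamma$.

\begin{lem}\label{config}
Let $G$ be fine. Let $V,V'$ be graph modules of the same dimension over the same field, with isomorphic configurations. Suppose that $H^0(X;V')=0$, and that $H^0(C;V)=0$ for every nontrivial component $C$ of every $X_E$. Then $V\cong V'$.
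\end{lem}

\pf The dimension of $D_e$ depends only on the dimension of the graph module. By (6.1) and Lemma~\ref{fine}(2), we have $U_e=D_e$ for $V$, and hence also for $V'$. So for both modules the kernel of $\bigoplus_eU_e\to H^1$ is the space of flat sections over $X_{E(\Gamma)}$. The $e$-coordinate of such a section vanishes if and only if the section extends flatly across $Y_e$.

Let $K_v$ be the part of this kernel whose coordinates outside $E(v)$ vanish. It equals $H^0(X_{E(v)})$. For $V$, it consists exactly of the sections supported on the pieces in $X_v$, by Lemma~\ref{fine}(2). Comparing dimensions, we get the same for $V'$.

Let $V_v$ be the set of those $a\in K_v$ such that, for each edge $e=[v,w]$, there is $b\in K_w$ for which $a+b$ has zero $e$-coordinate. Such an $a$ extends to a flat section over $X_v$. Conversely, every flat section over $X_v$ extends across $e$ to $X_w$, and so gives an element of $V_v$. Thus $V_v=H^0(X_v)$. For $a\in V_v$ and $b\in V_w$, the $e$-coordinate of $a+b$ vanishes exactly when $b$ is the parallel transport of $a$. We have recovered the local system on $\Gamma$ from the configuration.\epf

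\section{Free quotients}

We keep the notation of Section~6 and assume that $G$ is fine. Let $H\leqslant\Pi=\wh G$ be a finitely generated subgroup whose inclusion induces an isomorphism $\wh H\to\Pi$. This section proves the following.

\begin{thm}\label{free}
The image of $H$ in $\wh F$ is a free group, and $\wh F$ is its profinite completion.
\end{thm}

As in the work of Bridson, McReynolds, Reid and Spitler~\cite{BMRS}, we move representations between $G$ and $H$ and study their Galois conjugates. Representations of $F$ have no rigidity of their own, and the configurations of Section~6 take its place.

Let $k$ be the algebraic closure of $\Fp$. A {\it finite module} is a finite dimensional $k$-representation of $G$. It has finite image, so $G$, $H$ and $\Pi$ have the same finite modules. For the same reason, a homomorphism from $G$ or $H$ to $\GL_m(k[[s]])$ extends uniquely to a continuous homomorphism $\rho$ on $\Pi$. We call $\rho$ a {\it lattice}, and regard it as a module over $k((s))$. Cocycles extend in the same way. So for a finite module $\tau$, the spaces $H^0$, $Z^1$ and $H^1$ with coefficients in $\tau$ or $\tau\otimes\rho$ are the same for $G$ and $H$, naturally in $\tau$. We write $z(\cdot)=\dim Z^1(\cdot)$.

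Two lattices $\rho,\rho'$ are {\it Galois conjugate} over a common subfield $k_0$ if $\rho|_H$ is carried to $\rho'|_H$ by a $k_0$-isomorphism between the fields generated over $k_0$ by their matrix entries.

For a group $L$ and a matrix $J$ over $kL$ with finitely many columns, let $\rk_L J$ be the maximal rank of the image of $J$ under a homomorphism from $kL$ to a division ring. We need three known facts.

\begin{enumerate}
\item[(R1)] If $L$ is finitely generated torsion-free nilpotent, then $\rk_LJ$ is the limit of the normalized ranks of $J$ over $k[L/L_i]$, for any chain of finite index normal subgroups $L_i$ with trivial intersection. (By~\cite{LLS} this limit is the rank over the Ore field, which is maximal by~\cite{Jai}.)
\item[(R2)] If $L$ is finitely generated and $M_n$ is a chain of normal subgroups with trivial intersection and torsion-free nilpotent quotients, then $\rk_LJ=\lim\rk_{L/M_n}J$ \cite[Theorem 1.2 and Corollary 1.3]{Jai}.
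\item[(R3)] The ring $kF$ is a free ideal ring. So a finite matrix $J$ over $kF$ factors through a free module of rank $\rk_FJ$~\cite{Cohn}.
\end{enumerate}

Infinitely many rows are allowed in (R1), because the group ring is Noetherian. They are allowed in (R2), because $\rk_{L/M_n}J\leqslant\rk_LJ$ and the latter is attained on finitely many rows.

Let $P$ be the pro-$p$ completion of $F$, and let $L$ be the image of $H$ in $P$. The lower central quotients $P_n=P/\gamma_n(P)$ are torsion-free. Let $V_{n,m}$ be the regular $k$-representation of the finite group $P_n/P_n^{p^m}$. For a finite module $\tau$ put
$$f(\tau)=\lim_{n\to\infty}\lim_{m\to\infty}\frac{z(\tau\otimes V_{n,m})}{\dim V_{n,m}}.$$
Take a presentation of $H$ on $d$ generators. For each $L$-module $V$, the space $Z^1(H;\tau\otimes V)$ is the kernel, on $V^{d\dim\tau}$, of the Fox matrix twisted by $\tau$. This is a matrix $J_\tau$ over $kL$. By (R1) and (R2), the limit exists and
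$$f(\tau)=d\dim\tau-\rk_LJ_\tau.\eqno{(7.1)}$$
The same formula holds with $G$ and $F$ in place of $H$ and $L$. So (R3) gives
$$z(\tau\otimes V)\geqslant f(\tau)\dim V\eqno{(7.2)}$$
for every graph module $V$ over an extension of $k$. The function $f$ is additive on direct sums and subadditive on extensions, and $0\leqslant f(\tau)\leqslant d\dim\tau$.

\begin{lem}\label{large}
Let $\sigma$ be a finite module such that $f(\tau\otimes\sigma)\geqslant f(\tau)\dim\sigma$ for all finite modules $\tau$. Then $\sigma$ is a graph module.
\end{lem}

\pf Call such modules {\it large}. Direct sums and tensor products of large modules are large. Let $Q$ be the image of $G$ in $\GL(\sigma)$, and choose $u\in\sigma$ with trivial stabilizer in $Q$. The vectors $(1,qu)^{\otimes|Q|}$, $q\in Q$, are linearly independent. Since $kQ$ is an injective module, $(k\oplus\sigma)^{\otimes|Q|}=kQ\oplus\sigma'$ for some $\sigma'$. The $j$-th tensor power of this large module is the sum of a free module and $\sigma'^{\otimes j}$, and the relative dimension of the latter tends to zero. Hence $kQ$ is large.

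For each composition factor $\mu$ of $kQ$, we get
$$|Q|\,f(\tau\otimes\mu)\leqslant f(\tau\otimes\mu\otimes kQ)=f(\tau\otimes kQ)\dim\mu.$$
Summing over a composition series and using subadditivity, we see that all these inequalities are equalities. Taking $\mu=k$ gives
$$f(\tau\otimes kQ)=|Q|\,f(\tau)\quad\text{for all }\tau.\eqno{(7.3)}$$

Let $X^Q\to X$ be the regular cover with group $Q$. For a nonempty set $E$ of edges of $\Gamma$, define $U^Q_E(V)\subseteq H^1(X^Q;V)$ using all edges above $E$. Choose small finite index subgroups $G'_e\geqslant W_e$. Put $\tau^+=\bigoplus_{e\in E}k[G/G'_e]$, and let $\tau^-$ be the kernel of the augmentation $\tau^+\to k$. By Proposition~\ref{cores} and left exactness of $Z^1$, every graph module $V$ over $k$ satisfies
$$z(\tau^+\otimes V)-z(\tau^-\otimes V)=\dim V-\dim H^0(X;V)+\dim U_E(V).$$
We take the $G'_e$ so small that Proposition~\ref{cores} also applies to $\pi_1X^Q\cap G'_e$ in $\pi_1X^Q$. Then Shapiro's lemma and the double coset formula give
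$$z(\tau^+\otimes kQ\otimes V)-z(\tau^-\otimes kQ\otimes V)=|Q|\dim V-\dim H^0(X^Q;V)+\dim U^Q_E(V).$$

Put $V=V_{n,m}$, divide by $\dim V$, and pass to the limit. For a connected complex $C$ mapping to $X$, the limit of $\dim H^0(C;V)/\dim V$ is $1$ if $\pi_1C$ has trivial image in $F$, and is $0$ otherwise. Let $u_E$ and $u^Q_E$ be the limits for $U_E$ and $U^Q_E$. By (7.3), $u^Q_E=|Q|u_E$.

By (6.1) and Lemma~\ref{fine}(2), the number $\sum_{e\in E}u_{\{e\}}-u_E$ counts the trivial components of $X_E$. Since $F$ is torsion-free, the same expression for $X^Q$ counts the components of their preimages. Hence each trivial component of $X_E$ has $|Q|$ lifts, so its fundamental group dies in $Q$. Now let $E$ be the complement of $E(v)$. The component of $X_E$ that contains $X_v$ maps into the star of $v$ in $\Gamma$, which is a tree. So this component is trivial, and $\pi_1X_v$ dies in $Q$.\epf

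\begin{cor}\label{galois}
{\rm (1)} A lattice that is Galois conjugate over $k$ to a graph module is a graph module.

{\rm (2)} The first Betti number of $L$ is at most the rank of $F$.
\end{cor}

\pf (1) Let $\rho'$ be Galois conjugate to the graph module $\rho$, and let $\sigma_j$ be the reduction of $\rho'$ modulo $s^j$, regarded as a finite module. For $V=V_{n,m}$ we have
$$z(\tau\otimes V\otimes\sigma_j)\geqslant j\,z(\tau\otimes V\otimes\rho')=j\,z(\tau\otimes V\otimes\rho)\geqslant f(\tau)\dim V\dim\sigma_j.$$
The first inequality holds because the cocycles over $k[[s]]$ form a direct summand of a free module. The equality is computed on $H$, and the last inequality is (7.2). So all $\sigma_j$ are graph modules by Lemma~\ref{large}.

(2) Let $\sigma:L\to k^\times$ be a character. The matrix $J_{\tau\otimes\sigma}$ is the image of $J_\tau$ under an automorphism of $kL$, so $f(\tau\otimes\sigma)=f(\tau)$ by (7.1). Hence $\sigma$ is a graph module. Now count the characters of a fixed prime order different from $p$.\epf

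Let $x_1,\dots,x_r$ be a basis of $F$. We have $r\geqslant2$, since all vertices of $\Gamma$ have valence at least three. Choose $c_1,\dots,c_r\in k$ linearly independent over $\Fp$. Then the units $1+c_it$ generate a group $(\mathbb Z/p^2)^r$ modulo $t^{p+1}$. We choose a homomorphism $V:F\to\SL_2(k[t])$ such that:
\begin{enumerate}
\item[(a)] $V(x_i)\equiv{\rm diag}\bigl(1+c_it,(1+c_it)^{-1}\bigr)$ modulo $t^{p+1}$;
\item[(b)] $V$ is absolutely irreducible over $k(t)$, and $H^0(C;V)=0$ for every nontrivial component $C$ of every $X_E$.
\end{enumerate}
This is possible because the tuples satisfying (a) are Zariski dense in $\SL_2^r$ over $k(t)$, while (b) follows from finitely many nonempty open conditions of the form $\tr V(g)\ne2$ with $g\ne1$. For $a\in k$, let $V_a:\Pi\to\SL_2(k[[t-a]])$ be the lattice defined by $V$.

\begin{lem}\label{traces}
For every $h\in H$, we have $\tr V_0(h)\in k[t]$.
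\end{lem}

\pf Let $\rho$ be a lattice over the valuation ring of a finite extension of $k((t-b))$, and suppose that $\rho$ is Galois conjugate to $V_a$ over $k(t)$. We claim that $\tr\rho=\tr V_b$ on $\Pi$. By Corollary~\ref{galois}(1), $\rho$ is a graph module. By Proposition~\ref{cores}, for both $\rho$ and $V_a$ the space $U_e$ is the image of the map on $H^1$ induced by a fixed augmentation $k[G/G'_e]\to k$. This map can be computed on $H$, and so can $H^0$. Hence, over a common extension field, $\rho$ and $V_a$ have isomorphic configurations, and $\rho$ has no invariant vectors. By Lemma~\ref{config}, $\tr\rho=\tr V$ on $G$. The claim follows by continuity.

Let $E_a$ be the field generated over $k(t)$ by the entries of $V_a(H)$. Let $\Omega$ be an algebraically closed field of infinite transcendence degree over $k(t)$. Take any two $k(t)$-embeddings $j:E_a\to\Omega$ and $j':E_{a'}\to\Omega$. The images of the matrix entries generate a finitely generated $k[t]$-algebra $B$.

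By Noether normalization, $B[1/q]$ is finite over a polynomial ring $k[t,1/q][y_1,\dots,y_m]$ for some nonzero $q\in k[t]$. Choose $b$ with $q(b)\ne0$, and send the $y_i$ to elements of $k[[t-b]]$ that are algebraically independent over $k(t)$. This extends to an embedding of $B$ in the valuation ring of a finite extension of $k((t-b))$. By the claim, it sends both $j(\tr V_a(h))$ and $j'(\tr V_{a'}(h))$ to $\tr V_b(h)$.

Thus $\theta=j(\tr V_a(h))$ depends neither on $a$ nor on $j$. In particular, it is fixed by ${\rm Aut}(\Omega/k(t))$, so some power $\theta^{p^i}$ lies in $k(t)$. This power lies in $k[[t-a]]$ for every $a$, and so it is a polynomial. Finally, an element of $k[[t]]$ whose $p^i$-th power is a polynomial is itself a polynomial.\epf

{\it Proof of Theorem~\ref{free}.} By (a), the group $\Lambda=V_0(H)$ is a quotient of $L$, is trivial modulo $t$, and maps onto $(\mathbb Z/p^2)^r$. By (b) and Lemma~\ref{traces}, it spans a quaternion algebra over $k(t)$, which is split by Tsen's theorem. So $\Lambda$ embeds in $\SL_2(k(t))$, with the same traces, and acts on the Bruhat--Tits tree of $\SL_2(k((1/t)))$.

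An element of $\Lambda$ that fixes a vertex has trace in $k[t]\cap k[[1/t]]=k$. This trace is $2$, so the element is unipotent and its order divides $p$. The quotient of $\Lambda$ by the subgroup generated by these elements is free, and it maps onto $(\mathbb Z/p)^r$. Therefore there is an epimorphism $\psi:L\to F'$ onto a free group of rank $r$.

We claim that $\psi$ is injective. Let $L'\leqslant L$ be the image of a section of $\psi$. By Corollary~\ref{galois}(2), the image of $L'$ has finite index in the abelianization of $L$, and hence in each $L/\gamma_n(L)$. Let $\ell\in\ker\psi$. A positive power of $\ell$ lies in $L'\gamma_n(L)$. Applying $\psi$, we see that it lies in $\gamma_n(L)\leqslant\gamma_n(P)$. Since $P_n$ is torsion-free, $\ell\in\gamma_n(P)$ for all $n$, and so $\ell=1$. Thus $L$ is free of rank $r$. It is dense in $P$, so $P$ is its pro-$p$ completion by the Hopf property.

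Let $\ell_1,\dots,\ell_r$ be a basis of $L$, and let $\sigma:L\to\GL_m(k)$ be any representation. Choose matrices $\xi_i$ over $k[[s]]$ whose entries are algebraically independent over $k(s)$. The assignments $\ell_i\mapsto1+s\xi_i$ and $\ell_i\mapsto\sigma(\ell_i)+s\xi_i$ define lattices that are Galois conjugate over $k$. The first factors through $P$, so it is a graph module. By Corollary~\ref{galois}(1), so is the second, and hence so is $\sigma$.

Therefore the map $\Pi=\wh H\to\wh L$ factors through an epimorphism $\wh F\to\wh L$. Both groups are free profinite of rank $r$, so this is an isomorphism. It identifies the image of $H$ in $\wh F$ with $L$.\epf

\section{Actions on ordinary trees}

By Section~4, every rigid hyperbolic $\QVH$-group has a finite index normal subgroup $G$ with the following properties.

\begin{enumerate}
\item[(i)] $G$ acts freely on a good cubulation $\tX$.
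\item[(ii)] The hyperplanes are partitioned into sparse families $\cW_1,\dots,\cW_n$ with one-ended vertex groups.
\item[(iii)] Distinct hyperplanes whose carriers are at distance at most $n$ lie in different $G$-orbits.
\end{enumerate}

Indeed, we first arrange (i) and (ii), taking the orbits as families. We then pass to a further subgroup to get (iii), keeping the families. Until Theorem~\ref{main}, we fix such a group $G$ and a finitely generated subgroup $H\leqslant\Pi=\wh G$ with $\wh H=\Pi$. Let $T_j$ be the tree of $\cW_j$.

\begin{lem}\label{free-elt}
A nontrivial element of $\Pi$ fixes at most one edge of each $\wh T_j$, and for some $j$ it fixes no vertex. In particular, $\Pi$ is torsion-free.
\end{lem}

\pf The first claim is Theorem~\ref{known}(3). A nontrivial element of $G$ translates a combinatorial geodesic in $\tX$~\cite{Hag2}, so it is hyperbolic in some $T_j$. Now apply Lemma~\ref{elliptic} and (T2).\epf

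\begin{prop}\label{nosplit}
The group $H$ has no nontrivial splitting over an abelian subgroup.
\end{prop}

\pf Suppose that $H=H_1*_CH_2$ or $H=H_1*_C$, where $C$ is abelian (possibly trivial). By the universal properties, $\Pi$ is the corresponding profinite amalgam or HNN extension of the closures. Let $B$ be its standard profinite tree, with edge space $E$ and vertex space $V$.

The group $\ov C$ acts freely on some $\wh T_j$. Indeed, if $C\ne1$, choose $j$ such that some $c\in C$ fixes no vertex of $\wh T_j$. If a nontrivial element of $\ov C$ had a fixed vertex, then its fixed set would be a vertex or an edge, and $c$ would preserve this set.

Let $A$ be a vertex group of $T_j$. Then $\ov A$ acts freely on $E$, so $\Fp[[E]]$ is a product of copies of $\Fp[[\ov A]]$. The group $H^1(\ov A;\Fp[[\ov A]])$ is the inverse limit, under corestriction, of the groups $H^1(A';\Fp)$ for $A'$ of finite index in $A$. It vanishes by Proposition~\ref{transfer}(1). So by (T1) there is an $\ov A$-invariant element $\mu\in\Fp[[V]]$ of augmentation~$1$.

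Let $A_p$ be a Sylow $p$-subgroup of $\ov A$. It is infinite, since $\ov A$ contains $\wh{\mathbb Z}$. It fixes a vertex $v$ of $B$, because otherwise its invariant elements would have augmentation $0$. The element $\mu-v$ is the boundary of a unique element of $\Fp[[E]]$. That element is $A_p$-invariant, and so it is zero, as $A_p$ is infinite and acts freely on $E$. Thus $\mu=v$, and $\ov A$ fixes $v$.

The edge groups of $T_j$ are nontrivial and fix no edge of $B$. By (T2), adjacent vertex groups of $T_j$ fix the same vertex of $B$. Hence $\Pi$ fixes a vertex. This is impossible for an HNN extension. For an amalgam it gives, say, $\ov{H_1}=\Pi$ and $\ov{H_2}=\ov C$. Then $H_2$ is abelian, and $H$ maps onto the nontrivial finitely generated abelian group $H_2/C$ with $H_1$ in the kernel. This contradicts the density of $H_1$.\epf

The next lemma is a standard consequence of the Rips theory; compare~\cite{Sela}. Fix a finite generating set of $H$. The {\it displacement} of an action on a tree is the minimum, over all vertices $x$, of the largest distance by which a generator moves $x$.

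\begin{lem}\label{rips}
Let $H$ act on simplicial trees $B_1,B_2,\dots$. Suppose that each nontrivial element of $H$ fixes no segment of length $6$ in $B_i$ for all large $i$. Then the displacements are bounded.
\end{lem}

\pf Otherwise, rescale and pass to a limit. We get a nontrivial minimal action of $H$ on an $\mathbb R$-tree. Suppose that $h\ne1$ fixes an arc of it. Then $h$ is hyperbolic in $B_i$ for large $i$ in the chosen subsequence. Its axis contains almost all of the approximating segment, and its translation length is negligible in comparison. This has the following consequences.

No nontrivial element fixes a tripod. The commutator of two elements that fix a common arc, or translate a common line, fixes long segments in $B_i$, and so is trivial. If $h\ne1$ fixes an arc and $h'$ fixes a subarc, then $h'$ commutes with $h$. So $h'$ preserves the axes of $h$ and fixes the whole arc. Thus unstable arcs have trivial stabilizers, and the ascending chain condition holds. Finally, no element $h$ reflects a line, since $h^2\ne1$ would fix this line and has the same axes as $h$. So the stabilizers of arcs and of lines are abelian.

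By Guirardel's theorem~\cite[Theorem 5.1]{Gui}, either $H$ splits over the trivial group, or the tree is a graph of actions whose vertex actions are simplicial, of Seifert type, or axial. A simplicial piece gives a splitting over an arc stabilizer. A piece of Seifert type has trivial kernel and gives a cyclic splitting. An axial piece gives a splitting over a subgroup of a line stabilizer. Each case contradicts Proposition~\ref{nosplit}.\epf

The trees with finite stabilizers that approximate $T_j$ need not satisfy the hypothesis of Lemma~\ref{rips}. So we use a variant of the trees of cylinders of Guirardel and Levitt~\cite{GL}.

Let $T=T_j$. The {\it color} of an edge is its image in $G\bs T$. A {\it cylinder} is a maximal subtree whose edges all have one color. Let $S=S_j$ be the bipartite tree whose vertices are the vertices and the cylinders of $T$, with each cylinder joined to its vertices. The edge stabilizers of $S$ are the vertex groups of $T$, so $S$ is a quasiconvex $G$-tree.

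\begin{lem}\label{color}
Let $M$ be a closed normal subgroup of $\Pi$, possibly trivial, generated by elements that fix vertices of $\wh T$. Suppose that $J\leqslant\Pi$ fixes edges of at most one color in $M\bs\wh T$. Then any two vertices of $M\bs\wh T$ fixed by $J$ are at distance at most $2$ in $M\bs\wh S$. In particular, $J$ fixes no segment of length $6$ in $M\bs\wh S$.
\end{lem}

\pf Both quotients are profinite trees by (T4). If the fixed set of $J$ in $M\bs\wh T$ has more than one vertex, then it is a subtree whose edges all have one color $e$. Send each of its vertices to the adjacent cylinder of color $e$. This map is continuous and takes the same value at both ends of every edge, so it is constant.\epf

\begin{prop}\label{discrete}
The group $H$ preserves a component of $\wh S$.
\end{prop}

\pf By Lemma~\ref{fine}(1), there is a cofinal chain of fine finite index normal subgroups $G_i$ of $G$. Let $N_i$ be generated by the vertex stabilizers of $G_i$ in $T$. Put $\Pi_i=\Pi/\ov{N_i}$, and let $\wh T^{(i)}$ and $\wh S^{(i)}$ be the quotients of $\wh T$ and $\wh S$ by $\ov{N_i}$. Apply Theorem~\ref{free} to $G_i$ and $H\cap\ov{G_i}$. It shows that the image $H^{(i)}$ of $H$ in $\Pi_i$ is virtually free, with completion $\Pi_i$.

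A nontrivial element of $\Pi$ fixes edges of at most one color in $\wh T$. By compactness, the same is true in $\wh T^{(i)}$ for all large $i$. In particular, for large $i$ each edge group of $T$ fixes edges of only one color in $\wh T^{(i)}$. Fix such an $i$.

Let $B$ be a minimal $H^{(i)}$-tree with finite stabilizers, and let $J$ be an edge stabilizer. We claim that $J$ contains a conjugate of the image of an edge group of $T$. The one-edge splitting over $J$ gives an action of $\Pi_i$, without a fixed vertex, on a profinite tree whose edge stabilizers are the conjugates of $J$. The images of the vertex groups of $T$ are finite, so they fix vertices. If the claim failed, then adjacent vertex groups would fix the same vertex, and $\Pi_i$ would fix it too.

By (T2), there is an $H^{(i)}$-equivariant map from the vertices of $B$ to those of $\wh T^{(i)}$. By the claim and Lemma~\ref{color}, adjacent vertices go to points at distance at most $2$ in $\wh S^{(i)}$. Hence $H$ preserves a component $B_i$ of $\wh S^{(i)}$.

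By Lemma~\ref{color}, the trees $B_i$ satisfy the hypothesis of Lemma~\ref{rips}. So their displacements are bounded by some $d$. Consider the set of vertices of $\wh S$ whose images in $\wh S^{(i)}$ are moved at most $d$ by every generator of $H$. These sets are closed, nonempty and decreasing, so they have a common point. Since $\wh S=\varprojlim\wh S^{(i)}$, every generator moves this point at most $d$ in $\wh S$.\epf

\section{Elementwise conjugacy and the main theorem}

We keep the notation of Section~8. In the next two lemmas, $S$ is any of the trees $S_j$. By Lemmas~\ref{free-elt} and~\ref{color}, no nontrivial element of $\Pi$ fixes a segment of length $6$ in $\wh S$.

\begin{lem}\label{segment}
If $y\in\Pi$ maps a segment of $S$ of length $6$ into $S$, then $y\in G$.
\end{lem}

\pf Let $x_1,x_2$ be the endpoints. Then $y\in g_1\ov{G_{x_1}}\cap g_2\ov{G_{x_2}}$ for some $g_1,g_2\in G$. Since $G_{x_1}G_{x_2}$ is separable, we may take $g_1=g_2$. Then $g_1^{-1}y$ fixes the segment, so it is trivial.\epf

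\begin{lem}\label{axis}
Suppose that $h\in\Pi$ translates a line $\ell$ in a component of $\wh S$. Put $\Lambda=\ov{\langle h\rangle}$. Then the closure $\Lambda\ell$ of $\ell$ is the unique minimal $\Lambda$-invariant subtree of $\wh S$. Its components are the lines $\lambda\ell$, $\lambda\in\Lambda$.
\end{lem}

\pf An element of the abelian group $\Lambda$ that fixes a vertex of $\Lambda\ell$ fixes all of $\ell$. So $\Lambda$ acts freely on $\Lambda\ell$. By (T1), every invariant subtree $B\subseteq\Lambda\ell$ satisfies $H_1(\Lambda\bs B;\Fp)=H_1(\Lambda;\Fp)$, and this space has dimension at most one. The finite connected graph $\Lambda\bs\Lambda\ell$ has no vertex of valence less than two, so it is a circle. Hence every vertex of $\Lambda\ell$ has valence two, and $B=\Lambda\ell$. Uniqueness is (T3).\epf

\begin{prop}\label{element}
Every nontrivial $h\in H$ is conjugate in $\Pi$ into $G$. Moreover, it translates a line in the $H$-invariant component of some $\wh S_j$.
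\end{prop}

\pf For each $j$, fix a component of $\wh S_j$ as in Proposition~\ref{discrete}. Put $\Lambda=\ov{\langle h\rangle}$. If $h$ has an axis $\ell_j$ in this component, let $\Sigma_j$ be the set of edges of $\Lambda\ell_j$. If $h$ fixes a vertex of it, put $\Sigma_j=\varnothing$. Choose an integer $c$ that exceeds all the translation lengths of $h$ by at least $6$.

Let $U$ be an open normal subgroup of $\Pi$, and put $G_U=G\cap\Lambda U$. Collapsing the edges of $S_j$ that lie in $U\Sigma_j$ gives a quasiconvex $G_U$-tree. The collapse extends to the completions, where it collapses all of $\Sigma_j$. So $h$ fixes a vertex in the completion of each collapsed tree. By Lemma~\ref{elliptic}, some nontrivial $g\in G_U$ is elliptic in all collapsed trees. Thus, if $g$ has an axis in $S_j$, then all edges of this axis lie in $U\Sigma_j$.

Consider a path of length $n(n+1)c$ in a combinatorial axis of $g$ in $\tX$. Among any $n+1$ consecutive edges, two are dual to hyperplanes of one family $\cW_j$. We can choose them to give consecutive edges of the axis of $g$ in $T_j$, and by (iii) these have different colors. So for some $j$, our path gives at least $c$ changes of color in $T_j$. It therefore determines a segment of length at least $c$ in the axis of $g$ in $S_j$.

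There are finitely many $G$-orbits of paths of this length in $\tX$. Hence there are an index $j$ and a segment $\sigma\subseteq S_j$ of length $c$ such that, for arbitrarily small $U$, some $G$-translate of $\sigma$ has all its edges in $U\Sigma_j$. In particular, $\Sigma_j\ne\varnothing$. By compactness, $y\sigma\subseteq\Lambda\ell_j$ for some $y\in\Pi$. By Lemma~\ref{axis}, $y\sigma$ lies on a line that $h$ translates by at most $c-6$. So $y^{-1}hy$ maps a subsegment of $\sigma$ of length $6$ into $\sigma$, and $y^{-1}hy\in G$ by Lemma~\ref{segment}.\epf

The last step goes from elements to subgroups. It is an analogue, for the pair $G\leqslant\wh G$, of the main theorem of~\cite{BB}.

\begin{prop}\label{global}
The group $H$ is conjugate in $\Pi$ into $G$.
\end{prop}

\pf By Proposition~\ref{element}, we can choose $S=S_j$ such that some $h_0\in H$ has an axis $\ell_0$ in the $H$-invariant component of $\wh S$.

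Let $h\in H$ be any element with an axis $\ell$ in this component. Write $h=ygy^{-1}$ with $g\in G$. By Lemma~\ref{axis}, $g$ has an axis in $S$, and $y$ carries its closure to the closure of $\ell$. After multiplying $y$ by an element of $\ov{\langle h\rangle}$, we get
$$h\in yGy^{-1}\quad\text{and}\quad\ell\subseteq yS.\eqno{(9.1)}$$
Conjugating $H$, we may therefore assume that $h_0\in G$ and $\ell_0\subseteq S$.

Now let $h\in H$ be arbitrary. If $h\ell_0\cap\ell_0$ contains a segment of length $6$, then $h\in G$ by Lemma~\ref{segment}. Otherwise, for large $m$, the element $h_0^mh$ has an axis that shares a segment of length $6$ with $\ell_0$. Choose $y$ as in (9.1) for this element. Then $y^{-1}$ maps this segment of $S$ into $S$, so $y\in G$. Hence $h_0^mh\in G$, and $h\in G$.\epf

\begin{thm}\label{main}
Let $G$ be a rigid hyperbolic $\QVH$-group, let $H$ be a finitely generated residually finite group, and let $\Phi:\wh H\to\wh G$ be an isomorphism. Then $\Phi(H)$ is conjugate in $\wh G$ into $G$.
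\end{thm}

\pf Identify $H$ with $\Phi(H)$. Choose a finite index normal subgroup $G_0$ of $G$ with the properties (i)--(iii) of Section~8. The group $H_0=H\cap\ov{G_0}$ is finitely generated and normal in $H$, and its completion is $\wh{G_0}$. By Proposition~\ref{global}, after a conjugation we have $H_0\leqslant G_0$. This subgroup is non-elementary, since it is dense in $\wh{G_0}$. Every element of $H$ normalizes it, and so lies in $G$ by Lemma~\ref{normal}.\epf

\begin{thebibliography}{AA}

\bibitem{Agol} I. Agol, {\it The virtual Haken conjecture}, Doc. Math., {\bf 18} (2013), 1045--1087. With an appendix by I. Agol, D. Groves and J. Manning.

\bibitem{BHW} N. Bergeron, F. Haglund, D.T. Wise, {\it Hyperplane sections in arithmetic hyperbolic manifolds}, J. London Math. Soc., {\bf 83} (2011), 431--448.

\bibitem{BW} N. Bergeron, D.T. Wise, {\it A boundary criterion for cubulation}, Amer. J. Math., {\bf 134} (2012), 843--859.

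\bibitem{BB} O. Bogopolski, K.-U. Bux, {\it On subgroup conjugacy separability of hyperbolic $\QVH$-groups}, arXiv:1602.03229.

\bibitem{Bow} B.H. Bowditch, {\it Cut points and canonical splittings of hyperbolic groups}, Acta Math., {\bf 180} (1998), 145--186.

\bibitem{BCR} M.R. Bridson, M.D.E. Conder, A.W. Reid, {\it Determining Fuchsian groups by their finite quotients}, Israel J. Math., {\bf 214} (2016), 1--41.

\bibitem{BMRS} M.R. Bridson, D.B. McReynolds, A.W. Reid, R. Spitler, {\it Absolute profinite rigidity and hyperbolic geometry}, Ann. of Math., {\bf 192} (2020), 679--719.

\bibitem{CZ} S.C. Chagas, P.A. Zalesskii, {\it Hyperbolic 3-manifolds groups are subgroup conjugacy separable}, arXiv:1605.08981.

\bibitem{Cohn} P.M. Cohn, {\it Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem{DGP} F. Dahmani, V. Guirardel, P. Przytycki, {\it Random groups do not split}, Math. Ann., {\bf 349} (2011), 657--673.

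\bibitem{Gui} V. Guirardel, {\it Actions of finitely generated groups on $\mathbb R$-trees}, Ann. Inst. Fourier, {\bf 58} (2008), 159--211.

\bibitem{GL} V. Guirardel, G. Levitt, {\it Trees of cylinders and canonical splittings}, Geom. Topol., {\bf 15} (2011), 977--1012.

\bibitem{HaW} M.F. Hagen, D.T. Wise, {\it Cubulating hyperbolic free-by-cyclic groups: the irreducible case}, Duke Math. J., {\bf 165} (2016), 1753--1813.

\bibitem{Hag1} F. Haglund, {\it Finite index subgroups of graph products}, Geom. Dedicata, {\bf 135} (2008), 167--209.

\bibitem{Hag2} F. Haglund, {\it Isometries of CAT(0) cube complexes are semi-simple}, Ann. Math. Qu\'ebec, {\bf 47} (2023), 249--261.

\bibitem{HW} F. Haglund, D.T. Wise, {\it Special cube complexes}, Geom. Funct. Anal., {\bf 17} (2008), 1551--1620.

\bibitem{Hou} Y. Hou, {\it Cubical residual complexes and profinite rigidity of real hyperbolic lattices}, arXiv:2609.16020.

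\bibitem{Jai} A. Jaikin-Zapirain, {\it The universality of Hughes-free division rings}, Selecta Math., {\bf 27} (2021), Paper 74.

\bibitem{JSZ} A. Jaikin-Zapirain, H. Souza, P. Zalesski, {\it Profinite detection of free products and free factors}, arXiv:2603.16674.

\bibitem{KK} M. Kapovich, B. Kleiner, {\it Hyperbolic groups with low-dimensional boundary}, Ann. Sci. \'Ecole Norm. Sup., {\bf 33} (2000), 647--669.

\bibitem{LLS} P. Linnell, W. L\"uck, R. Sauer, {\it The limit of $\Fp$-Betti numbers of a tower of finite covers with amenable fundamental groups}, Proc. Amer. Math. Soc., {\bf 139} (2011), 421--434.

\bibitem{Liu} Y. Liu, {\it Finite-volume hyperbolic 3-manifolds are almost determined by finite quotient groups}, Invent. Math., {\bf 231} (2023), 741--804.

\bibitem{M1} A. Minasyan, {\it Separable subsets of GFERF negatively curved groups}, J. Algebra, {\bf 304} (2006), 1090--1100.

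\bibitem{M2} A. Minasyan, {\it Hereditary conjugacy separability of right angled Artin groups and its applications}, Groups Geom. Dyn., {\bf 6} (2012), 335--388.

\bibitem{M3} A. Minasyan, {\it On double coset separability and the Wilson--Zalesskii property}, arXiv:2208.04058.

\bibitem{MZ} A. Minasyan, P. Zalesskii, {\it Virtually compact special hyperbolic groups are conjugacy separable}, Comment. Math. Helv., {\bf 91} (2016), 609--627.

\bibitem{OW} Y. Ollivier, D.T. Wise, {\it Cubulating random groups at density less than $1/6$}, Trans. Amer. Math. Soc., {\bf 363} (2011), 4701--4733.

\bibitem{Ribes} L. Ribes, {\it Profinite graphs and groups}, Springer, 2017.

\bibitem{Sela} Z. Sela, {\it Acylindrical accessibility for groups}, Invent. Math., {\bf 129} (1997), 527--565.

\bibitem{Shep} S. Shepherd, {\it Semistability of cubulated groups}, arXiv:2203.11244.

\bibitem{Stover} M. Stover, {\it Lattices in ${\rm PU}(n,1)$ that are not profinitely rigid}, Proc. Amer. Math. Soc., {\bf 147} (2019), 5055--5062.

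\bibitem{Swarup} G.A. Swarup, {\it On the cut point conjecture}, Electron. Res. Announc. Amer. Math. Soc., {\bf 2} (1996), 98--100.

\bibitem{Wilton} H. Wilton, {\it Surface groups among cubulated hyperbolic and one-relator groups}, Preprint (2024).

\bibitem{WZ} H. Wilton, P. Zalesskii, {\it Distinguishing geometries using finite quotients}, Geom. Topol., {\bf 21} (2017), 345--384.

\bibitem{Wise} D.T. Wise, {\it The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies, {\bf 209}, Princeton University Press, 2021.

\bibitem{Xu} X. Xu, {\it Profinite rigidity in lattices of ${\rm PSL}(2,\mathbb C)$}, arXiv:2608.07350.

\end{thebibliography}
\end{document}
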